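\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,hyperref}
\usepackage[a4paper,margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remarks}{Remarks}
\newcommand{\E}{{\mathbb E}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CI}{{\mathcal I}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\bh}{{\mathbf h}}
\newcommand{\bk}{{\boldsymbol\kappa}}
\newcommand{\bu}{{\mathbf u}}
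\newcommand{\bv}{{\mathbf v}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\by}{{\mathbf y}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\one}{{\mathbf 1}}

\begin{document}

\title[Chowla--Elliott estimates along independent polynomials]{Quantitative Chowla and Elliott estimates along independent polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frantzikinakis proved an averaged Chowla--Elliott conjecture along independent polynomials, in which the length $X$ of the correlation tends to infinity before the range $N$ of the shifts. We prove a quantitative version for every independent family of degree at most $d$, in any number of variables and in the whole range $N\le X^{1/d}$. The rate in $N$ is the one that Matom\"aki, Radziwi{\l}{\l}, and Tao obtained for linear shifts, and it becomes a power of $N$ when $X$ is large. Only one sequence has to be multiplicative, and next to the M\"obius function we allow von Mangoldt factors. These results come from an inequality, valid in every measure preserving system, that bounds correlations along independent polynomials by a power of two-point correlations.
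\end{abstract}

\maketitle

\section{Introduction}
Write $\lambda$ for the Liouville function, $[N]$ for $\{1,\dots,N\}$, and $\E$ for an average. Chowla \cite{Ch} conjectured that $\lambda(m)\lambda(m+n_1)\cdots\lambda(m+n_\ell)$ has mean value zero for all distinct $n_1,\dots,n_\ell\in\N$. Elliott's conjecture \cite{El}, as corrected in \cite{MRT}, makes the same prediction for strongly aperiodic multiplicative functions. Matom\"aki, Radziwi{\l}{\l}, and Tao \cite{MRT} proved both conjectures on average over the shifts. For $10\le N\le X$ their estimate for $\lambda$ reads
\begin{equation}\label{E:MRT}
\E_{\bn\in[N]^\ell}\big|\E_{m\in[X]}\lambda(m)\lambda(m+n_1)\cdots\lambda(m+n_\ell)\big|\ll\frac{\log\log N}{\log N}+\frac1{(\log X)^{1/3000}}.
\end{equation}
Frantzikinakis \cite{F18} showed that a far thinner average suffices: the shifts can be $n,n^2,\dots,n^\ell$, or any independent polynomials in several variables. His proof uses an ergodic theorem from \cite{FK}. It gives no rate, and $X$ must tend to infinity first.

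Several related results have appeared since. Logarithmic averages along independent sequences are treated in \cite{F20}. The higher uniformity theorem of \cite{MRTTZ} gives qualitative cancellation for general polynomial patterns when $N\ge X^\varepsilon$. Strong bounds for a large class of patterns, with $N$ of order $X^{1/d}$ and without absolute values, are in \cite{MTW}. Averaged correlations of the M\"obius and von Mangoldt functions with linear shifts are estimated in \cite{Li22,LT}. Finally, the two-point case of the corrected Elliott conjecture was recently proved by OpenAI \cite{OAI}, and sharper bounds for $\lambda$ and $\mu$ at a fixed shift followed in \cite{Li26,Hu}.

We show that correlations along \emph{any} independent family are bounded by a power of two-point correlations. This holds for arbitrary bounded sequences and at finite scales. For independent polynomials $p_1,\dots,p_\ell$ of degree at most $d$ it has the following consequences.

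\smallskip
$\bullet$ The estimate \eqref{E:MRT} holds for the shifts $p_1(\bn),\dots,p_\ell(\bn)$ and all $3\le N\le X^{1/d}$, with another positive constant in place of $1/3000$. There is a version for all bounded multiplicative functions.

\smallskip
$\bullet$ In the regime of \cite{F18}, where $X\to\infty$ first, the average is $O(N^{-c})$.

\smallskip
$\bullet$ The Hardy--Littlewood--Chowla conjecture holds on average along these shifts, in the presence of a M\"obius factor, once $N$ grows faster than every power of $\log X$.

\smallskip
For polynomials of distinct degrees in one variable, the inverse theorem behind these statements is due to Peluse \cite{P20}; see also \cite{PP,KMPWW}. Over finite fields linear independence is enough \cite{P19}. Over the integers there is an additional difficulty. The pattern $m,\,m+n^2,\,m+2n^2+n$ is independent, but at scales much larger than $N$ it looks like an arithmetic progression. Degree lowering therefore leaves behind slowly varying functions whose correlations need not be simple. We remove them by the substitution
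\[
n=a^dw+\kappa/a,\qquad a\text{ prime},\quad a\mid\kappa .
\]
If $p$ has degree at most $d$, then $p(n)-p(\kappa/a)$ is a polynomial in $(a,\kappa)$. A slowly varying function is insensitive to the short shift $p(\kappa/a)$, so van der Corput differencing in $(a,\kappa)$ eliminates it. An oscillating function leaves a phase with a pole at $a=0$, and this phase survives the differencing. This substitution is the main new ingredient. We combine it with PET induction \cite{B,TZ}, the dual--difference interchange of Peluse and Prendiville \cite{PP}, and a form of the seminorm smoothing of Frantzikinakis and Kuca \cite{FKu}.

\section{Main results}
\subsection{Definitions and notation}
Integer valued polynomials $p_1,\dots,p_\ell$ on $\Z^r$ are \emph{independent} if no non-trivial linear combination of them is constant. We put $p_0:=0$, and $d$ is an upper bound for the degrees. For sequences $a_0,\dots,a_\ell$ on $\Z$ let
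\[
\CE(N,X):=\E_{\bn\in[N]^r}\Big|\E_{m\in[X]}\prod_{j=0}^\ell a_j(m+p_j(\bn))\Big|.
\]
We always take $N^d\le X$. Then $|m+p_j(\bn)|\le X_1$, where $X_1$ is a fixed integer multiple of $X$ determined by the polynomials.

Arithmetic functions are extended to even functions on $\Z$ that vanish at $0$. A function is \emph{$1$-bounded} if its modulus is at most $1$, and $\CM$ is the class of $1$-bounded multiplicative functions. For $f\in\CM$ let
\[
M(f;X,Q):=\inf_{|t|\le X,\ \chi}\ \sum_{p\le X}\frac{1-\operatorname{Re}\big(f(p)\overline{\chi(p)}p^{-it}\big)}p,
\]
where $\chi$ ranges over the Dirichlet characters of modulus at most $Q$. The function $f$ is \emph{strongly aperiodic} if $M(f;X,Q)\to\infty$ as $X\to\infty$ for every fixed $Q$.

\subsection{Averaged Chowla--Elliott estimates}
In this section $c>0$ depends only on $r$ and $d$, and implied constants may depend on the polynomials.

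\begin{theorem}\label{T:main}
Let $p_1,\dots,p_\ell$ be independent and let $3\le N\le X^{1/d}$. Let $a_0,\dots,a_\ell$ be $1$-bounded sequences, one of which is a function $f\in\CM$.
\begin{enumerate}
\item[(i)] With $Q:=\min\{(\log X)^{1/125},(\log N)^{1/c}\}$ we have
\[
\CE(N,X)\ll\frac{\log\log N}{\log N}+\frac1{(\log X)^c}+\exp\big(-cM(f;X_1,Q)\big).
\]
\item[(ii)] If $f$ is strongly aperiodic, then $\CE(N,X)\ll N^{-c}+\varepsilon(X)$. Here $\varepsilon(X)\to0$ as $X\to\infty$, and the function $\varepsilon$ depends only on $f$ and the polynomials.
\end{enumerate}
\end{theorem}

\begin{remarks}
$\bullet$ For $f=\lambda$ or $\mu$ the last term in (i) can be dropped, since $M(f;X_1,Q)\gg\log\log X$ for large $X$ (see \cite[Section~1]{MRT}).

$\bullet$ Part (ii) is optimal up to the value of $c$. Indeed, $\CE(N,X)\ge N^{-r}$ if $a_0=\lambda$, $a_1(m)=\lambda(m-p_1(1,\dots,1))$, and the other sequences equal $1$.

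$\bullet$ The main theorem of \cite{F18} follows. If the correlations converge to $C(\bn)$ along a sequence of values of $X$, then (ii) gives $\E_{\bn\in[N]^r}|C(\bn)|\ll N^{-c}$. By the correspondence principle and \cite{L}, the mean of $|C|^2$ is the same along all F{\o}lner sequences. Hence $C(\bn)\to0$ in uniform density.
\end{remarks}

For the M\"obius function each factor contributes its own saving, and the von Mangoldt function $\Lambda$ is allowed.

\begin{theorem}\label{T:primes}
Let $p_1,\dots,p_\ell$ be independent and $0<\varepsilon<1/3$. Suppose that $k\ge1$ of the sequences $a_j$ equal $\mu$, and that each of the others is either $\Lambda$ or $1$-bounded. If $N=N(X)\le X^{1/d}$ and $\log N/\log\log X\to\infty$, then for large $X$
\[
\CE(N,X)\ll_\varepsilon\Big(\frac{\log\log X}{\log N}+\frac1{(\log X)^{1/3-\varepsilon}}\Big)^k.
\]
\end{theorem}

\subsection{Control by two-point correlations}
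A \emph{system} is a probability space with an invertible measure preserving map $T$, and $TF:=F\circ T$. Both theorems rest on the next inequality.

\begin{theorem}\label{T:control}
Let $p_1,\dots,p_\ell$ be independent and let $F_0,\dots,F_\ell$ be $1$-bounded functions on a system. For all integers $N\ge1$ and $1\le L\le N^c$ we have
\[
\E_{\bn\in[N]^r}\Big|\int\prod_{j=0}^\ell T^{p_j(\bn)}F_j\Big|\ll\min_{0\le j\le\ell}\Big(\E_{l,l'\in[L]}\Big|\int T^lF_j\cdot\overline{T^{l'}F_j}\Big|^2\Big)^c.
\]
\end{theorem}

We deduce it from an inverse theorem with polynomial bounds.

\begin{theorem}\label{T:inverse}
There is $C=C(r,d)$ with the following property. Let $0<\delta\le1/2$ and $N\ge\delta^{-C}$. Let $p_1,\dots,p_\ell$ be independent, with integer coefficients of modulus at most $1/\delta$. Suppose that $1$-bounded functions $F_0,\dots,F_\ell$ on a system satisfy
\[
\Big|\E_{\bn\in[N]^r}\int\prod_{j=0}^\ell T^{p_j(\bn)}F_j\Big|\ge\delta .
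\]
Then for each $j$ there is a positive integer $q\le\delta^{-C}$ such that
\[
\big\|\E_{l\in[L]}T^{ql}F_j\big\|_2\ge\delta^C\qquad\text{for all }1\le L\le N^{1/C}.
\]
\end{theorem}

\subsection{Patterns in arithmetic sequences}
The equidistribution of sign patterns proved in \cite{F18} also becomes quantitative.

\begin{corollary}\label{C:signs}
Let $p_1,\dots,p_\ell$ be independent, let $f_0,\dots,f_\ell\colon\N\to\{-1,1\}$ be strongly aperiodic multiplicative functions, and fix signs $\epsilon_0,\dots,\epsilon_\ell$. Let $d_X(\bn)$ be the proportion of $m\in[X]$ with $f_j(m+p_j(\bn))=\epsilon_j$ for every $j$. Then, uniformly for $3\le N\le X^{1/d}$,
\[
\E_{\bn\in[N]^r}\big|d_X(\bn)-2^{-\ell-1}\big|\ll N^{-c}+o_{X\to\infty}(1).
\]
If all $f_j$ equal $\lambda$, the left side is also $\ll\log\log N/\log N+(\log X)^{-c}$.
\end{corollary}

\subsection{Further remarks and open problems}
Independence is necessary in Theorem~\ref{T:control}. For a dependent family there are integers $c_0,\dots,c_\ell$, not all zero, such that $\sum c_j=0$ and $\sum c_jp_j$ is a constant $b$. On $\T^2$ take $T(x,y)=(x,y+x)$, $F_0=e(c_0y-bx)$, and $F_j=e(c_jy)$ for $j\ge1$. The left side of the inequality is then $1$ and the right side is $L^{-c}$. Thus an extension of Theorem~\ref{T:main} to dependent families needs arithmetic information of higher order, and we do not obtain one.

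We also do not prove the bound $N^{-c}+(\log X)^{-c}$ for $\lambda$ in the whole range. By Lemma~\ref{L:sequences} it would follow from a two-point estimate that saves a power of $\log X$ uniformly for shifts up to a power of $\log X$. The estimates in \cite{OAI,Li26,Hu} are stated for fixed shifts. Lastly, we do not know whether Theorem~\ref{T:inverse} holds for all $L\le\delta^CN$.

\subsection{Notation and conventions}
We write $\T=\R/\Z$ and $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\Z$. In Sections~\ref{SS:box}--\ref{S:inverse}, functions of $x\in\Z$ are periodic, with no restriction on the period, and $\E_x$ is the mean over a period. Choices that depend on $x$ are made periodically.

\section{Key ingredients from number theory and additive combinatorics}
\subsection{Multiplicative functions}
We use three results, all in Section~\ref{S:arith}. The third is needed only for Theorem~\ref{T:main}(ii) and the first bound of Corollary~\ref{C:signs}.

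\begin{theorem}[{\cite[Lemma~2.2 and Theorem~2.3]{MRT}}]\label{T:MRT}
Let $f\in\CM$ and let $X,H,V\ge10$ satisfy
\[
(\log H)^5\le V\le\min\big\{H^{1/250},\ (\log X)^{1/125},\ e^{M(f;X,V)/3}\big\}.
\]
There is a set $\CS\subset[X]$, omitting $O(X\log V/\log H)$ integers, such that
\[
\sup_\theta\int_\R\Big|\sum_{x\le n\le x+H}\one_\CS(n)f(n)e(n\theta)\Big|\,dx\ll\frac{(\log H)^{1/4}\log\log H}{V^{1/4}}\,HX.
\]
\end{theorem}

\begin{theorem}[{\cite[Theorem~2.2]{Li22}}]\label{T:Li}
Fix $A>5$ and $0<\varepsilon<1/3$. Let $H\le\exp(\sqrt{\log X})$ with $\log H/\log\log X\to\infty$. Let $\CS$ be the set of $n\le X$ with a prime factor in each of the intervals
\[
\big[(\log X)^{33A},\,H(\log X)^{-4A}\big],\qquad\big[\exp((\log X)^{2/3+\varepsilon/2}),\,\exp((\log X)^{1-\varepsilon/2})\big].
\]
Then
\[
\sup_\theta\int_0^X\Big|\sum_{x\le n\le x+H}\one_\CS(n)\mu(n)e(n\theta)\Big|\,dx\ll_{A,\varepsilon}\frac{HX}{(\log X)^{A/5}}.
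\]
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.2]{OAI}}]\label{T:OAI}
If $f\in\CM$ is strongly aperiodic and $l,l'\in\N$ are distinct, then $\E_{m\in[X]}f(m+l)\overline{f(m+l')}\to0$ as $X\to\infty$.
\end{theorem}

\subsection{Polynomials}
For a finite set $P$, the notation $h\sim P$ means that $h$ is the difference of two independent uniform elements of $P$. In this notation, and in the box norms below, a positive integer $S$ stands for $[S]$.

The first lemma is Weyl's inequality; see for instance the abelian case of \cite[Theorem~8.6]{GT}, with equal side lengths.

\begin{lemma}\label{L:Weyl}
Let $P(\by)=\sum_\gamma P_\gamma\by^\gamma$ have degree at most $d$ and coefficients in $\T$. If $|\E_{\by\in[K]^r}e(P(\by))|\ge\eta$, where $0<\eta\le1/2$, then there is a positive integer $q\le\eta^{-O(1)}$ such that $\|qP_\gamma\|\le\eta^{-O(1)}/K$ for all $\gamma\ne0$.
\end{lemma}

\begin{lemma}\label{L:Remez}
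Let $P\in\Z[h_1,\dots,h_s]$ have degree at most $d$ and contain the monomial $\prod h_i^{u_i}$. Let $h_i\sim H_i$ be independent and $0<\tau<1$. Then $|P(\bh)|\ge\tau^s\prod H_i^{u_i}$ outside an event of probability $O_{s,d}(\tau^{1/d}+\max_i1/H_i)$.
\end{lemma}
\begin{proof}
Suppose that a real polynomial of one variable has the term $bh^u$ with $b\ne0$. By the Remez inequality, the part of $[-H,H]$ where its modulus is below $\tau|b|H^u$ consists of $O(1)$ intervals of total length $O(\tau^{1/d}H)$. Apply this to one variable at a time.
\end{proof}

\subsection{Box norms}\label{SS:box}
Put $\Delta_hf(x):=f(x+h)\overline{f(x)}$ and $\partial_h\beta(x):=\beta(x+h)-\beta(x)$. For $\bh\in\Z^t$ let $\Delta_\bh$ and $\partial_\bh$ be the iterated operators. Thus $\Delta_\bh f(x)=\prod_{\omega\in\{0,1\}^t}\CC_\omega f(x+\omega\cdot\bh)$, where $\CC_\omega$ conjugates once for each zero entry of $\omega$. For a tuple $\bP=(P_1,\dots,P_t)$ of finite sets let
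\[
U(f;\bP):=\E_{\bh\sim\bP}\E_x\,\Delta_\bh f(x).
\]
This is symmetric in the $P_i$, and for $t\ge1$ it is the $2^t$-th power of a translation invariant seminorm. We use the following standard facts, in which $f$ is $1$-bounded.
\begin{enumerate}
\item[(B1)] $U(f;\bP,\bP')=\E_{\bh\sim\bP}U(\Delta_\bh f;\bP')$, and $U(f;\bP,P')\ge|U(f;\bP)|^2$.
\item[(B2)] $U(f;\bP,q[L'])\ge U(f;\bP,q[L])-O(L'/L)$.
\item[(B3)] If $\phi\ge0$ and $S\ge2qL$, then $\E_{h\sim S}\,\phi(h)\ge\frac L{2S}\,\E_{h\sim q[L]}\,\phi(h)$.
\item[(B4)] Let $\bu$ range over a product of $t$ finite sets. If $b_i$ is $1$-bounded and independent of $u_i$, then, with $\bu^\omega:=(u_1^{\omega_1},\dots,u_t^{\omega_t})$,
\[
\Big|\E_x\E_\bu F(x,\bu)\prod_{i=1}^tb_i(x,\bu)\Big|^{2^t}\le\E_x\E_{\bu^0,\bu^1}\prod_\omega\CC_\omega F(x,\bu^\omega).
\]
\end{enumerate}
Facts (B1) and (B4) follow from the Cauchy--Schwarz inequality, and $x$ in (B4) may range over any probability space. For (B2), split $[L]$ into intervals of length $L'$. For (B3), compare the two weights.

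\begin{definition}
A function $u$ on $\Z$ is \emph{$S$-stable} if every interval of length $S$ contains $O(1)$ points $x$ with $u(x+1)\ne u(x)$.
\end{definition}
Such a function is constant between $x$ and $x+v$ for all $x$ outside a set of density $O(|v|/S)$. Every function is $1$-stable.

\section{Van der Corput differencing}
Consider a finite list of non-constant polynomials in variables $\by$, whose coefficients may involve other variables. Degrees and leading forms refer to $\by$. A \emph{step} chooses a member $R_*$ of minimal degree, called the pivot, and a shift $\bh$. It replaces each member $R$ by
\[
R(\by+\bh)-R_*(\by)\quad\text{and}\quad R(\by)-R_*(\by),
\]
and then discards the polynomials that do not depend on $\by$. The next lemma is Bergelson's PET induction \cite{B}.

\begin{lemma}\label{L:PET}
The number of steps before the list is empty is bounded in terms of its initial length and degree.
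\end{lemma}
\begin{proof}
Record the number of distinct leading forms in each degree. A step preserves these numbers above $\deg R_*$ and lowers the number in degree $\deg R_*$. So the record decreases lexicographically. The length of the list at most doubles at each step, and K\"onig's lemma gives a uniform bound.
\end{proof}

For a stable function, differencing gives control at a longer scale. The bookkeeping with a distinguished function follows \cite{TZ}.

\begin{proposition}\label{P:PET}
There are $t\ge2$, depending only on $r,d,m$, and $C$, depending also on the stability constant, with the following property. Let $0<\eta\le1/2$ and $k\ge0$. Let $R_1,\dots,R_m\in\Z[y_1,\dots,y_r]$ have degrees in $[k+1,d]$ and coefficients of modulus at most $B$. Let $\CW\subset\Z^r$ be a cube of side $W$, and let $H,S$ be positive integers with
\[
\eta^{-C}\le H\le\eta^CW,\qquad \eta BH^k\le S\le\eta^CS',\qquad\text{where }S':=WH^k.
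\]
Suppose that $G_0,\dots,G_m$ are $1$-bounded, $G_0$ is $S$-stable, and
\[
\Big|\E_x\E_{\by\in\CW}\,G_0(x)\prod_{i=1}^mG_i(x+R_i(\by))\Big|\ge\eta.
\]
Then $U(G_0;S',\dots,S')\ge\eta^C$, with $t$ entries $S'$.
\end{proposition}
\begin{proof}
The case $m=0$ follows from (B1). Otherwise translate $x$ by $-R_i$, where $R_i$ has maximal degree. The average takes the form
\begin{equation}\label{E:list}
\E_x\,b(x)\,\E_{\by\in\CW}\prod_RG_R(x+R(\by)),
\end{equation}
where $R$ runs over a list as above and all functions are $1$-bounded. Call the member $R^\circ$ that carries $G_0$ the \emph{target}. Van der Corput's inequality states that for $1$-bounded $F$
\[
|\E_x\,b(x)\E_\by F(x,\by)|^2\le\E_{\bh\sim[H']^r}\big|\E_{x,\by}F(x,\by+\bh)\overline{F(x,\by)}\big|+O(H'/W).
\]
Followed by the translation $x\mapsto x-R_*(\by)$, it performs a step on \eqref{E:list}. The discarded factors form the new function $b$.

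We perform steps as long as $D:=\deg R^\circ\ge2$, treating each shift as a new vector of variables. Whenever possible we choose a pivot whose leading form differs from that of $R^\circ$. The new target is $R^\circ(\by+\bh)-R_*(\by)$. If $D>k+1$, the shift is \emph{short} and $H'=\lceil\eta^{-C_0}\rceil$. If $D\le k+1$, it is \emph{long} and $H'=H$. The constant $C_0$ is chosen below, and $C$ is chosen last.

Give weight $1$ to the variables $\by$ and to the long variables, and weight $0$ to the short ones. Call a polynomial \emph{heavy} if it depends on $\by$ and its leading form contains a monomial of weight at least $k+1$. We claim that at every stage:
\begin{enumerate}
\item[(a)] the target has maximal degree in the list;
\item[(b)] $R^\circ$ is heavy, and so is $R^\circ-R$ for every other member $R$.
\end{enumerate}
Both hold at the start. After a step, each polynomial to be examined in (b) is either a translate $(R^\circ-R)(\by+\bh)$ of a heavy polynomial, or has the form
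\[
\big[R^\circ(\by+\bh)-R^\circ(\by)\big]+(R^\circ-R)(\by),
\]
where the second summand is heavy or zero. The leading form of the bracket is obtained by applying $\bh\cdot\nabla$ to that of $R^\circ$. For a long shift this preserves weights, and for a short shift its degree is at least $k+1$. So the bracket is heavy. All its monomials involve $\bh$, while those of the second summand do not. Hence nothing cancels, and (b) follows. For (a), the new target has degree $D$ if the leading forms of $R^\circ$ and $R_*$ differ. Otherwise all members have the same leading form. The new list then has degrees at most $D-1$, and the new target has degree exactly $D-1$.

By Lemma~\ref{L:PET} we reach $D=1$ after $O(1)$ steps. The modulus of the resulting average \eqref{E:list} has mean at least $\eta^{O(1)}$ over the shifts, with an exponent independent of $C_0$. All coefficients are $O(B)$. When $D$ first became at most $k+1$, all monomials had weight at most $k+1$, and later steps preserve this.

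Let $R$ now run over the members other than the target and over two copies of the polynomial $0$. By (b), some variable $y_{i(R)}$ has a coefficient $c_R$ in $R^\circ-R$ whose degree in the long variables is exactly $k$. If $C_0$ is large, Lemma~\ref{L:Remez} lets us fix the shifts so that \eqref{E:list} has modulus at least $\eta^{O(1)}$ and
\[
\eta^{O(1)}H^k\le|c_R|\le\eta^{-O(1)}BH^k\le\eta^{-O(1)}S\qquad\text{for every }R.
\]
Put $M_R:=\lceil\eta^{C_1}S'/|c_R|\rceil$, with $C_1$ large. For each $R$ and $u_R\in[M_R]$, add $u_R$ to $y_{i(R)}$ and subtract $u_R\,\partial R/\partial y_{i(R)}$ from $x$. The error $O(\max M_R/W)$ is acceptable. The factor belonging to $R$ is now independent of $u_R$, where $b$ belongs to $R=0$, and the argument of $G_0$ has increased by $\sum c_Ru_R$. By (B4),
\[
U\big(G_0;(c_R[M_R])_R\big)\ge\eta^{O(1)}.
\]

We replace the progressions $c_R[M_R]$ by $S'$ one at a time. Let $\phi(v)\ge0$ be the value of $U(\Delta_vG_0;\,\cdot\,)$ on the other entries. Then $\phi\ge\eta^{O(1)}$ at $\eta^{O(1)}M_R$ multiples of $c_R$ in $[-S'/4,S'/4]$. Stability gives $|\phi(v+1)-\phi(v)|\ll1/S$. Since $|c_R|\le\eta^{-O(1)}S$, it follows that $\phi\ge\eta^{O(1)}$ at $\eta^{O(1)}|c_R|M_R\ge\eta^{O(1)}S'$ integers in $[-S'/2,S'/2]$. Thus $\E_{v\sim S'}\phi(v)\ge\eta^{O(1)}$, as required. None of these exponents depends on $C$. Finally, (B1) lets us increase the number of entries to a fixed $t$.
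\end{proof}

\section{Frequencies of local eigenfunctions}\label{S:freq}
\noindent{\bf Working assumptions.} In this section and the next, $0<\delta\le1/2$, and $p_0,\dots,p_\ell$ are linearly independent polynomials; in particular $p_0$ is no longer zero. They have degree at most $d$, zero constant term, and integer coefficients of modulus at most $1/\delta$. For $1$-bounded functions let
\[
\CI(f_0,\dots,f_\ell):=\E_{\bn\in[N]^r}\E_x\prod_{j=0}^\ell f_j(x+p_j(\bn)).
\]
A quantity is \emph{large} if its modulus is at least $\delta^{O(1)}$, \emph{moderate} if its modulus is at most $\delta^{-O(1)}$, and \emph{negligible} if it is $O(N^{-c})$ for a constant $c>0$. An element $\theta\in\T$ is \emph{major} if $\|q\theta\|$ is negligible for some moderate $q\in\N$. The constants in a conclusion depend on $r,d,\ell$ and on the constants in the hypotheses. We assume $N\ge\delta^{-C}$, with $C$ sufficiently large in terms of all of them.

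Fix $\sigma\in\{1,\frac32,2,\dots,d\}$ and put
\[
k:=\lfloor\sigma\rfloor,\qquad S:=\lceil N^\sigma\rceil,\qquad S^+:=\lceil N^{\sigma+1/2}\rceil.
\]
The symbol $\bS^+$ denotes a tuple $(S^+,\dots,S^+)$ whose length depends only on $r,d,\ell,\sigma$ and may change from one statement to the next. \emph{When $\sigma=d$, this tuple is empty.}

\begin{definition}
A \emph{local eigenfunction} is a $1$-bounded function $g$ for which there is an $S$-stable $\beta\colon\Z\to\T$, its \emph{frequency}, such that $\E_x|g(x+1)-e(\beta(x))g(x)|$ is negligible.
\end{definition}
Translates, conjugates, and products of $O(1)$ local eigenfunctions are local eigenfunctions. Telescoping and stability give, for some $c_0\in(0,1]$,
\begin{equation}\label{E:eigen}
\E_x|g(x+v)-e(v\beta(x))g(x)|\ll|v|N^{-c_0},\qquad v\in\Z.
\end{equation}

\begin{proposition}\label{P:freq}
Let $g_0,\dots,g_\ell$ be local eigenfunctions with frequencies $\beta_0,\dots,\beta_\ell$. Suppose that $g_0$ vanishes outside a set $E$ with $S$-stable indicator, and that $\CI(g_0,\dots,g_\ell)$ is large. Then with large probability in $x$ and $\bv\sim\bS^+$, all vertices $x+\omega\cdot\bv$ lie in $E$ and $\partial_\bv\beta_0(x)$ is major.
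\end{proposition}
\begin{proof}
Let $Y:=\lceil\delta^{-C_1}\rceil$ and $\eta:=\delta/\log Y$, with $C_1$ a large constant. The exponents in the bounds $\eta^{O(1)}$ below do not depend on $C_1$. We can therefore choose $C_1$ so that these bounds exceed $Y^{-1/10}$, and errors $O(1/(\delta Y))$ are harmless.

\smallskip
\emph{Step 1: the substitution.} Choose an interval $(a_0,a_0+Y^2]\subset(Y^3,2Y^3]$ containing $\gg Y^2/\log Y$ primes. Put $W:=\lfloor N/a_0^d\rfloor$ and $K:=\lceil N^{c_0/(4d)}\rceil$. We average over
\[
\bw\in[W]^r,\qquad z=(a,\bk)\in(a_0,a_0+Y^2]\times[K]^r.
\]
Let $\nu(z):=a^r$ if $a$ is a prime dividing every coordinate of $\bk$, and $\nu(z):=0$ otherwise. Expressions multiplied by $\nu(z)$ are read as zero off its support.

Fix a prime $a$. Under the weight $\nu$, the vector $\bk/a$ is uniform in $[\lfloor K/a\rfloor]^r$, up to a negligible error. Adding to it a uniform element of $[a^d]^r$ changes its distribution negligibly. Since $a^dW=N(1+O(1/Y))$, the vector $\bn=a^d\bw+\bk/a$ is uniform in $[N]^r$ up to $O(1/Y)$ in total variation.

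For a multi-index with $1\le|\gamma|\le d$ set
\[
Z_\gamma(z,\bw):=(a^d\bw+\bk/a)^\gamma-(\bk/a)^\gamma.
\]
Every term in its expansion contains a factor $a^d$ and at most $d-1$ factors $1/a$. So $Z_\gamma$ is a polynomial with integer coefficients. Its degree in $z$ is $d|\gamma|$, and its leading form in $\bw$ is $a^{d|\gamma|}\bw^\gamma$. Hence
\[
Q_j(z,\bw):=p_j(a^d\bw+\bk/a)-p_j(\bk/a)
\]
is also an integer polynomial. Let $E_0:=E$, let $E_j:=\Z$ for $j\ge1$, and define the $S$-stable functions
\[
\psi_{j,z}(x):=\one_{E_j}(x)\,e\big(\beta_j(x)\,p_j(\bk/a)\big).
\]
Applying \eqref{E:eigen} with $v=p_j(\bk/a)$, we obtain
\begin{equation}\label{E:start}
\Big|\E_{x,\bw,z}\,\nu(z)\prod_j\psi_{j,z}(x+Q_j(z,\bw))\prod_jg_j(x+Q_j(z,\bw))\Big|\ge\eta^{O(1)}.
\end{equation}

\smallskip
\emph{Step 2: removing the functions $g_j$.} We perform steps on the list $Q_0,\dots,Q_\ell$ in the variables $z$, with numerical shifts $h_1,h_2,\ldots\in\Z^{1+r}$. The factors $\nu$ and $\psi_{j,z}$ are carried along. Once the list is empty we make one more step, with pivot $0$. By Lemma~\ref{L:PET} the number $s$ of steps is at most some $s_0=s_0(d,\ell)$.

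Let $\alpha_i$ be the first coordinate of $h_i$. We impose a genericity condition on these numbers. Let $\mathcal V$ consist of $0,\pm1$ and all coefficients of the polynomials $\sum m_jp_j$ with integers $|m_j|\le2^{s_0+1}$. Consider the non-zero polynomials among
\begin{equation}\label{E:generic}
\sum_{\omega\in\{0,1\}^{s_0}}c_\omega(\omega\cdot\boldsymbol\xi)^u,\qquad c_\omega\in\mathcal V,\quad0\le u\le d^2.
\end{equation}
There are $O(1)$ of them. We require that none become the zero polynomial after the substitution $\xi_1=\alpha_1,\dots,\xi_i=\alpha_i$. At each step this excludes $O(1)$ values of $\alpha_i$. It ensures in particular that the sums $\omega\cdot\alpha$ are distinct.

After $i$ steps we shall have
\[
|\E_{x,\bw}\,b(x,\bw)\,\E_zF(x,\bw,z)|\ge\eta^{O(1)},\qquad|b|\le1,\qquad|F|\le\nu_i(z):=\prod_{\omega\in\{0,1\}^i}\nu(z+\omega\cdot\bh).
\]
Write $a_\omega:=a+\omega\cdot\alpha$ and $\Pi:=\prod_\omega a_\omega$. If $\nu_i(a,\cdot)$ is not identically zero, the $a_\omega$ are distinct primes. By the Chinese remainder theorem, $\nu_i(a,\cdot)$ is then $\Pi^r$ times the indicator of one residue class modulo $\Pi$. Its mean on any cube of side at least $K_1:=Y^{2^{s_0+2}}$ is therefore $O(1)$.

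It follows that translating $z$ by $u\in[Y]\times[K_1]^r$ costs $O(1/Y)$. By the Cauchy--Schwarz inequality,
\[
\E_{u,u'}\E_{x,\bw,z}F(x,\bw,z+u)\overline{F(x,\bw,z+u')}\ge\eta^{O(1)}.
\]
The mean of $|F(x,\bw,z+u)|$ over the last $r$ coordinates of $u$ is $O(1)$. So translating $z$ by $-u'$ costs $O(1/Y)$, and each value of the first coordinate of $u-u'$ contributes $O(1/Y)$. We can thus fix a permitted shift $h_{i+1}=u-u'$ with
\[
\big|\E_{x,\bw,z}F(x,\bw,z+h_{i+1})\overline{F(x,\bw,z)}\big|\ge\eta^{O(1)}.
\]
Subtracting the pivot from $x$ completes the step. Copies of the $g_j$ whose arguments no longer depend on $z$ form the new $b$.

After the last step the $g_j$ and $b$ have disappeared, and
\begin{equation}\label{E:after}
\Big|\E_{x,\bw,z}\,\nu_s(z)\prod_{j=0}^\ell\prod_{\omega\in\{0,1\}^s}\CC_\omega\psi_{j,z+\omega\cdot\bh}\big(x+R_{j,\omega}(z,\bw)\big)\Big|\ge\eta^{O(1)}.
\end{equation}
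Translate $x$ so that $R_{0,0}=0$. Each $R_{j,\omega}$ is an integer combination of the polynomials $Q_{j'}(z+\omega'\cdot\bh,\bw)$, with coefficients of modulus at most $2^{s+1}$. All shifts $h_i$ are moderate.

\smallskip
\emph{Step 3: near and far factors.} Each $R=R_{j,\omega'}$ has the form
\[
R=\sum_{1\le|\gamma|\le d}R^\gamma,\qquad R^\gamma=\sum_\omega c_{\gamma,\omega}Z_\gamma(z+\omega\cdot\bh,\bw),\qquad c_{\gamma,\omega}\in\mathcal V.
\]
The coefficient of $\bw^\gamma$ in $R^\gamma$ is $\pi_\gamma(a):=\sum_\omega c_{\gamma,\omega}(a+\omega\cdot\alpha)^{d|\gamma|}$. We claim that $R^\gamma=0$ if $\pi_\gamma$ is the zero polynomial. In that case $\sum_\omega c_{\gamma,\omega}(\omega\cdot\alpha)^u=0$ for all $u\le d|\gamma|$. By genericity the corresponding polynomials \eqref{E:generic} vanish identically. Hence $\sum_\omega c_{\gamma,\omega}\phi(\omega)=0$ for every polynomial $\phi$ of degree at most $d|\gamma|$. Taking $\phi(\omega)=Z_\gamma(z+\omega\cdot\bh,\bw)$ proves the claim.

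Call $R$ \emph{near} if $R^\gamma=0$ whenever $|\gamma|>k$, and \emph{far} otherwise. If $R$ is far, choose $\gamma$ with $R^\gamma\ne0$ and $|\gamma|$ maximal. The coefficient of $\bw^\gamma$ in $R$ is then the non-zero polynomial $\pi_\gamma(a)$. So, apart from $O(1)$ values of $a$, which contribute $O(1/Y)$, every far polynomial has degree at least $k+1$ in $\bw$. Its coefficients, as a polynomial in $\bw$, are at most $N^{1/2}$ in modulus.

Partition $[W]^r$, up to a negligible part, into cubes of side $W':=\lfloor W/Y\rfloor$. Choose a cube $\CW$ on which \eqref{E:after} persists, and a point $\bw_0\in\CW$. For $\bw\in\CW$ and all $z$ in our range,
\[
Z_\gamma(z+\omega\cdot\bh,\bw)=(a_0^d\bw_0)^\gamma+O(N^{|\gamma|}/Y).
\]
Thus each near $R_{j,\omega}$ is within $O(S/(\delta Y))$ of an integer $x_{j,\omega}$ that is independent of $z$ and $\bw$, and we take $x_{0,0}=0$. By stability, replacing $R_{j,\omega}$ by $x_{j,\omega}$ costs $O(1/(\delta Y))$. The near factors then combine into one $S$-stable function
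\[
G_z(x):=\prod_{(j,\omega)\text{ near}}\CC_\omega\psi_{j,z+\omega\cdot\bh}(x+x_{j,\omega}).
\]

\smallskip
\emph{Step 4: removing the far factors.} Suppose that $\sigma<d$. For $z$ in a set of $\nu_s$-weight at least $\eta^{O(1)}$, the average over $x$ and $\bw\in\CW$ of $G_z$ times the far factors has modulus at least $\eta^{O(1)}$. Apply Proposition~\ref{P:PET} on $\CW$ with
\[
B=N^{1/2},\qquad H=\lfloor N^{(\sigma-1/2)/k}\,Y^{-3d-2}\rfloor,\qquad S'=W'H^k.
\]
Its hypotheses hold because $N^{1/4}\le H\ll W'/Y$, $BH^k\le S$, and $Y^{-O(1)}S^+\le S'\le S^+/2$. Box norms are non-negative, so averaging over all $z$ gives
\begin{equation}\label{E:cubes}
\big|\E_x\E_{\bv\sim(S',\dots,S')}\E_z\,\nu_s(z)\,\Delta_\bv G_z(x)\big|\ge\eta^{O(1)}.
\end{equation}
By (B1) the length of $\bv$ can be taken to depend only on $r,d,\ell$. If $\sigma=d$ there are no far factors, and \eqref{E:cubes} already holds with $\bv$ empty.

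\smallskip
\emph{Step 5: separating the poles.} With large probability in $(x,\bv)$, the average over $z$ in \eqref{E:cubes} has modulus at least $\eta^{O(1)}$. By (B3) this remains true for $\bv\sim\bS^+$. Fix such a pair. The indicators in $\Delta_\bv G_z(x)$ do not depend on $z$, so they all equal $1$. In particular all vertices of the cube lie in $E$, and
\[
\Delta_\bv G_z(x)=e\Big(\sum_\omega P_\omega(\bk_\omega/a_\omega)\Big),\qquad P_\omega:=\pm\sum_{j\,:\,(j,\omega)\text{ near}}\partial_\bv\beta_j(x+x_{j,\omega})\,p_j,
\]
where $(a_\omega,\bk_\omega)=z+\omega\cdot\bh$. Write $P_{\omega,\gamma}\in\T$ for the coefficients of $P_\omega$.

There are at least $\eta^{O(1)}Y^2>d2^s$ values of $a$ for which the $\nu_s$-weighted average over $\bk$ has modulus at least $\eta^{O(1)}$. For each of them, parametrize the support by $\bk=\bk^*+\Pi\by$, with $\bk^*\in(-\Pi,0]^r$. Up to a negligible error, $\by$ ranges over $[\lfloor K/\Pi\rfloor]^r$. By Lemma~\ref{L:Weyl}, every non-constant coefficient of the phase, as a polynomial in $\by$, is major. The coefficient of $\by^\gamma$ equals
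\begin{equation}\label{E:coef}
\sum_\omega(\Pi/a_\omega)^{|\gamma|}P_{\omega,\gamma}
\end{equation}
plus a combination, with moderate integer coefficients, of the $P_{\omega,\gamma'}$ with $|\gamma'|>|\gamma|$.

We show by downward induction on $|\gamma|$ that every $P_{\omega,\gamma}$ is major. By the inductive hypothesis, \eqref{E:coef} is major for each of our values of $a$. The integer matrix $((\Pi/a_\omega)^{|\gamma|})_{a,\omega}$ has rank $2^s$. Indeed, a null vector $(t_\omega)$ gives a polynomial
\[
\sum_\omega t_\omega\prod_{\omega'\ne\omega}(a+\omega'\cdot\alpha)^{|\gamma|}
\]
with more roots than its degree, and evaluating it at $a=-\omega\cdot\alpha$ shows that $t_\omega=0$. The entries of the matrix are moderate, so Cramer's rule completes the induction.

Finally, the $p_j$ are linearly independent and have moderate integer coefficients. Cramer's rule, applied to the coefficients of $P_0$, shows that $\partial_\bv\beta_0(x)$ is major.
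\end{proof}

\section{Proof of the inverse theorem}\label{S:inverse}
We keep the working assumptions of Section~\ref{S:freq}.

\begin{definition}
A $1$-bounded function $f$ is \emph{$\bP$-structured} if $U(f;\bP,q[L])$ is large for some moderate $q\in\N$ and some $L$ with $1/L$ negligible.
\end{definition}
If $\Delta_\bh f$ is $\bP'$-structured with large probability in $\bh\sim\bP$, then $f$ is $(\bP,\bP')$-structured. To see this, use (B2) to obtain a common $L$, pigeonhole $q$, and apply (B1). Our goal is structure with respect to the empty tuple.

\subsection{Local Fourier analysis}
Given $L$, put
\[
A_\theta f(x):=\E_{l\in[L]}f(x+l)e(-l\theta),\qquad\Phi_L(\xi):=|\E_{l\in[L]}e(l\xi)|^2.
\]
For $1$-bounded $f$ and an interval $J$, let $\rho_x$ be the measure on $\T$ with density $|J|^{-1}|\sum_{v\in J}f(x+v)e(-v\xi)|^2$. Its mass is at most $1$. Expanding the squares gives
\begin{align}
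\int e(l\xi)\,d\rho_x(\xi)&=\E_{v\in J}\Delta_lf(x+v)+O(|l|/|J|),\label{E:rho1}\\
\int\Phi_L(\xi-\theta)\,d\rho_x(\xi)&=\E_{v\in J}|A_\theta f(x+v)|^2+O(L/|J|).\label{E:rho2}
\end{align}
A \emph{block} is a member of a given partition of $\Z$ into intervals of length $S$. Suppose that $1/L$ is negligible, and that $\beta$ and a $1$-bounded function $u$ are constant on blocks. Since $A_\theta f(x+1)=e(\theta)A_\theta f(x)+O(1/L)$, the function $u(x)A_{\beta(x)}f(x)$ is a local eigenfunction with frequency $\beta$.

\begin{lemma}\label{L:U2}
If $f$ is $(S)$-structured, then $\E_xf(x)g(x)$ is large for some local eigenfunction $g$.
\end{lemma}
\begin{proof}
By (B2) and (B3) we may assume that $q=1$ and $L\le N^{1/2}$. Take $J=[S]$. Up to negligible errors, \eqref{E:rho1} and \eqref{E:rho2} give
\[
U(f;S,L)=\E_x\iint\Phi_L(\xi-\xi')\,d\rho_x(\xi)\,d\rho_x(\xi')\le\E_x\max_\theta\E_{v\in[S]}|A_\theta f(x+v)|^2.
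\]
Fixing $x$ modulo $S$, we obtain a partition into blocks and a function $\beta$, constant on blocks, such that $g_1(x):=A_{\beta(x)}f(x)$ has large mean square. Now
\[
\E_x|g_1(x)|^2=\E_{l\in[L]}\E_xf(x+l)\,\overline{e(l\beta(x))g_1(x)}.
\]
Fix a suitable $l$ and translate $x$.
\end{proof}

\subsection{One arbitrary function}
\begin{lemma}\label{L:one}
Suppose that $\CI(f_0,\dots,f_\ell)$ is large and that $f_j$ is a local eigenfunction for every $j\ne i$. Then $f_i$ is $\bS^+$-structured.
\end{lemma}
\begin{proof}
By symmetry take $i=0$, and write $f=f_0$. We have $\CI=\E_xf\overline D$, where $D=\E_\bn D_\bn$ and each
\[
D_\bn(x):=\prod_{j\ge1}\overline{f_j(x+p_j(\bn)-p_0(\bn))}
\]
is a local eigenfunction. Let $c_0$ be admissible in \eqref{E:eigen} for all $D_\bn$, put $L:=\lceil N^{c_0/3}\rceil$, and let $\theta$ range over the multiples of $1/L$ in $\T$. Partition $\Z$ into blocks $I$, write $\|\cdot\|_I$ for the normalized $L^2$ norm on $I$, and set
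\[
\tau_I(\theta):=\E_{x\in I}A_\theta f(x)\overline{A_\theta D(x)},\qquad m_I:=\Big(\sum_\theta\|A_\theta D\|_I^{4/3}\Big)^{3/4}.
\]
Parseval's identity on $\Z/L\Z$ gives $\CI=\E_I\sum_\theta\tau_I(\theta)$ and $\sum_\theta\|A_\theta f\|_I^2\le1$.

The frequency of $D_\bn$ takes $O(1)$ values $\xi$ on $I$. By \eqref{E:eigen},
\[
\|A_\theta D_\bn\|_I\le\sum_\xi\Phi_L(\xi-\theta)^{1/2}+\epsilon_{I,\bn},\qquad\E_I\,\epsilon_{I,\bn}\ll(LN^{-c_0})^{1/2}\ll1/L.
\]
Since $\Phi_L(\xi)^{1/2}\ll(1+L\|\xi\|)^{-1}$, the triangle inequality gives $\E_Im_I\ll1$. By H\"older's inequality,
\[
\sum_\theta|\tau_I(\theta)|\le\max_\theta|\tau_I(\theta)|^{1/5}\sum_\theta\big(\|A_\theta f\|_I\|A_\theta D\|_I\big)^{4/5}\le\max_\theta|\tau_I(\theta)|^{1/5}\,m_I^{4/5}.
\]
Another application shows that $2\eta:=\E_I\max_\theta|\tau_I(\theta)|\gg|\CI|^5$ is large.

On each block let $\beta$ be a maximizing value of $\theta$. Let $E$ be the union of the blocks where the maximum is at least $\eta$. There is a $1$-bounded $u$, constant on blocks and supported on $E$, such that $g_0(x):=u(x)A_{\beta(x)}f(x)$ satisfies $\E_xg_0(x)\overline{A_{\beta(x)}D(x)}\ge\eta$. Expanding the last factor, we find $l\in[L]$ for which
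\[
\CI\big(g_0\,e(l\beta),f_1(\cdot+l),\dots,f_\ell(\cdot+l)\big)
\]
is large. Apply Proposition~\ref{P:freq} and pigeonhole the denominator. We obtain a moderate $q$ such that, with large probability in $x$ and $\bv\sim\bS^+$,
\begin{equation}\label{E:good}
\text{all }x+\omega\cdot\bv\text{ lie in }E\quad\text{and}\quad\|q\,\partial_\bv\beta(x)\|\text{ is negligible}.
\end{equation}

Define $\rho_x$ using $J=(-S,S]$. If $x$ lies in a block $I\subset E$, then $I\subset x+J$ and $\|A_{\beta(x)}f\|_I\ge\eta$. By \eqref{E:rho2} and the decay of $\Phi_L$, the arc $\|\xi-\beta(x)\|\le L^{-1/2}$ has large $\rho_x$-measure. Let $L':=\lceil N^{c'}\rceil$ with $c'>0$ small. Averaging translates does not increase a box norm, and it preserves the mean. Hence, up to a negligible error, \eqref{E:rho1} gives
\begin{align*}
U(f;\bS^+,q[L'])&\ge\E_{l\sim L'}U\big(\E_{y\in J}\Delta_{ql}f(\cdot+y);\bS^+\big)\\
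&=\E_x\E_{\bv\sim\bS^+}\int\Phi_{L'}\Big(q\sum_\omega(-1)^{|\omega|}\xi_\omega\Big)\prod_\omega d\rho_{x+\omega\cdot\bv}(\xi_\omega).
\end{align*}
The integrand is non-negative. It is at least $1/2$ when \eqref{E:good} holds and each $\xi_\omega$ lies in the arc around $\beta(x+\omega\cdot\bv)$. So the right side is large.
\end{proof}

\subsection{Raising the scale}
As in \cite{FKu}, we now pass control back and forth between the functions.

\begin{proposition}\label{P:raise}
Let $\bS=(S,\dots,S)$ have length depending only on $r,d,\ell,\sigma$. Suppose that whenever $\CI(f_0,\dots,f_\ell)$ is large, every $f_j$ is $\bS$-structured. Then the same holds with $\bS^+$ in place of $\bS$.
\end{proposition}
\begin{proof}
Let $J\subset\{0,\dots,\ell\}$ be non-empty, and consider the tuples in which $f_j$ is a local eigenfunction for all $j\notin J$. Say that $j\in J$ is \emph{controlled by $\bP$} if $f_j$ is $\bP$-structured for every such tuple with $\CI$ large. We prove by induction on $|J|$ that all $j\in J$ are controlled by a tuple $\bS^+$. The case $|J|=1$ is Lemma~\ref{L:one}.

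Let $|J|\ge2$, and let $\bS^+$ be the tuple obtained for sets of size $|J|-1$. We claim that if $i\in J$ is controlled by $(\bP,S)$, where $\bP$ has bounded length $t$, then every $j\in J\setminus\{i\}$ is controlled by $(\bP,\bS^+)$.

Suppose that $\CI(f_0,\dots,f_\ell)$ is large. Put
\[
D_\bn(x):=\prod_{j\ne i}f_j(x+p_j(\bn)-p_i(\bn)),\qquad D:=\E_\bn D_\bn.
\]
If $f_i$ is replaced by $\overline D$, the average becomes $\E_x|D|^2\ge|\CI|^2$. Hence $D$ is $(\bP,S)$-structured. So $\Delta_\bh D$ is $(S)$-structured with large probability in $\bh\sim\bP$. By Lemma~\ref{L:U2} there are local eigenfunctions $g_\bh$, taken to be zero for the remaining $\bh$, such that
\[
\E_{\bh\sim\bP}\E_x\,\Delta_\bh D(x)\,g_\bh(x)
\]
is large. Fix the subtracted variables in $\bh$, so that $\bh$ is uniform in a translate of $P_1\times\dots\times P_t$. Each factor of $\Delta_\bh D(x)$ other than $D(x+h_1+\dots+h_t)$ is independent of some coordinate of $\bh$. Expand this one factor as an average over $\bn$ and apply (B4). We find that
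\[
\E_{\bh^0,\bh^1}\E_\bn\E_x\,\Delta_{\bh^1-\bh^0}D_\bn(x+h_1^0+\dots+h_t^0)\prod_\omega\CC_\omega g_{\bh^\omega}(x)
\]
is large. (For $t=0$ this step is not needed.) The product over $\omega$ is a local eigenfunction, and $\bh^1-\bh^0\sim\bP$. Thus, with large probability in $\bh\sim\bP$, the average $\CI$ is large on a tuple with a local eigenfunction in position $i$ and with $\Delta_\bh f_j$ in each position $j\ne i$. The inductive hypothesis applies to this tuple. It shows that $\Delta_\bh f_j$ is $\bS^+$-structured for $j\in J\setminus\{i\}$, which proves the claim.

Since $|J|\ge2$, it follows that if all indices in $J$ are controlled by $(\bP,S)$, then all are controlled by $(\bP,\bS^+)$. Starting from $\bS$, we remove the entries $S$ one at a time. This completes the induction, and $J=\{0,\dots,\ell\}$ gives the proposition.
\end{proof}

\subsection{Proof of Theorems~\ref{T:inverse} and \ref{T:control}}
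\begin{proof}[Proof of Theorem~\ref{T:inverse}]
Absorb the constant terms of the polynomials in the functions. Then add $n_1^{d+1}$ to each of $p_0=0,p_1,\dots,p_\ell$. This does not change the integral and makes the $\ell+1$ polynomials linearly independent. After renaming $d+1$ as $d$, the working assumptions hold.

Consider first periodic functions $f_j$ with $\CI(f_0,\dots,f_\ell)$ large. Apply Proposition~\ref{P:PET} to the polynomials $p_i-p_j$, $i\ne j$, with $k=0$, $S=1$, $W=N$, $H=\lceil N^{1/2}\rceil$, $B=2/\delta$, and a large $\eta\le\delta/2$. It shows that $f_j$ is $(N,\dots,N)$-structured. Now use Proposition~\ref{P:raise} for $\sigma=1,\frac32,\dots,d$ in turn. The last tuple is empty. Therefore
\[
\E_x|\E_{l\in[L]}f_j(x+ql)|^2
\]
is large for a moderate $q$ and some $L\gg N^c$. By (B2) it is large for all $L\le N^{c/2}$.

For a general system, a point $y$, and a large integer $P$, let $f_{j,y}$ be the $P$-periodic extension of $m\mapsto F_j(T^my)$, $m\in[P]$. As $P\to\infty$, the integral of $\CI(f_{0,y},\dots,f_{\ell,y})$ tends to the average in the theorem. So the periodic case applies on a set of $y$ of measure $\gg\delta$. Pigeonhole $q$, integrate over $y$, and let $P\to\infty$ along a sequence on which $q$ is constant.
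\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:control}]
After splitting $\bn$ into residue classes modulo a common denominator, we may assume that the coefficients are integers. Fix $j$, and put
\[
\phi(h):=\Big|\int T^hF_j\cdot\overline{F_j}\Big|^2.
\]
Let $\delta_0>0$ be the left side of the inequality. We must show that $\E_{h\sim L}\phi(h)\gg\delta_0^{O(1)}$. Let $\delta$ be a small constant multiple of $\delta_0^2$, so that $\delta\le1/2$ and the coefficients are at most $1/\delta$. Let $C$ be as in Theorem~\ref{T:inverse}, and take $c\le1/C$.

We have $\phi(0)\ge\delta_0^4$, so the term $h=0$ suffices when $L\le2\delta^{-C}$. Otherwise $N\ge\delta^{-C}$. By the Cauchy--Schwarz inequality, Theorem~\ref{T:inverse} applies to $T\times T$ and the functions $F_i\otimes\overline{F_i}$. It gives $q\le\delta^{-C}$ such that $\E_{h\sim q[L']}\phi(h)\ge\delta^{2C}$ for $L'=\lfloor L/(2q)\rfloor$. Now (B3) gives $\E_{h\sim L}\phi(h)\gg\delta^{3C}$.
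\end{proof}

\section{Averaged Chowla--Elliott estimates along independent polynomials}\label{S:arith}
We return to the notation of Section~2. For a sequence $a$ let
\[
\CF(a;L):=\sup_\theta\E_{x\in[X_1]}\big|\E_{l\in[L]}a(x+l)e(l\theta)\big|.
\]

\begin{lemma}\label{L:sequences}
There is $c_1=c_1(r,d)\in(0,1/2]$ with the following property. If $a_0,\dots,a_\ell$ are $1$-bounded, $a_i$ is even, and $1\le L\le N^{c_1}$, then
\[
\CE(N,X)\ll\big(\CF(a_i;L)+1/L\big)^{c_1}.
\]
\end{lemma}
\begin{proof}
Apply Theorem~\ref{T:control} to the shift on $\Z/10X_1\Z$, with $F_0=a_0\one_{[X]}$ and $F_j=a_j\one_{[-X_1,X_1]}$ for $j\ge1$. Its left side is a constant multiple of $\CE(N,X)$. If $\rho$ is the spectral measure of $F_i$, the average on its right side equals
\[
\iint\Phi_L(\xi-\xi')\,d\rho(\xi)\,d\rho(\xi')\le\sup_\theta\big\|\E_{l\in[L]}e(l\theta)T^lF_i\big\|_2^2\ll\CF(a_i;L)+L/X.
\]
Finally, $L/X\le1/L$.
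\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}
(i) Put $C:=10/c_1$, take $c\le1/(250C)$, and write $M:=M(f;X_1,Q)$. Let $H$ be the largest integer with
\[
\log H\le\min\big\{c_1\log N,\ (\log X)^{1/(125C)},\ e^{M/(3C)}\big\}.
\]
If $H$ is bounded, the assertion is trivial. Otherwise $V:=(\log H)^C$ is at most $Q$, and Theorem~\ref{T:MRT} applies at the scale $X_1$. Extend the set $\CS$ symmetrically to the negative integers. Replacing $f$ by $f\one_\CS$ changes $\CE(N,X)$ by $O(\log\log H/\log H)$. Moreover $\CF(f\one_\CS;H)\ll V^{-1/5}$. By Lemma~\ref{L:sequences},
\[
\CE(N,X)\ll V^{-c_1/5}+\frac{\log\log H}{\log H}\ll\frac{\log\log H}{\log H}.
\]
The definition of $H$ now gives the stated bound.

(ii) The Cauchy--Schwarz inequality gives
\[
\CF(f;L)^2\le\E_{l,l'\in[L]}\big|\E_{x\in[X_1]}f(x+l)\overline{f(x+l')}\big|.
\]
By Theorem~\ref{T:OAI} there are positive integers $L_0(X)\to\infty$ such that the right side is at most $2/L$ for all $L\le L_0(X)$. Apply Lemma~\ref{L:sequences} with $L=\min\{\lfloor N^{c_1}\rfloor,L_0(X)\}$. \qed

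\subsection{Proof of Theorem~\ref{T:primes}}
As in \cite{Li22,LT}, we use cancellation on typical integers and a sieve on the rest. Put $H:=\lfloor\min\{N^{c_1},\exp(\sqrt{\log X})\}\rfloor$. Let $\CS$ be the set of Theorem~\ref{T:Li} at the scale $X_1$, extended symmetrically, with $A$ large in terms of $\ell$ and $c_1$. Replace the $k$ copies of $\mu$ by $\mu(1-\one_\CS)$, one at a time. Since $\Lambda/\log X_1$ is $1$-bounded on $[-X_1,X_1]$, Lemma~\ref{L:sequences} shows that each replacement costs
\[
O\big((\log X)^{\ell-c_1A/5}\big)=O\big((\log X)^{-k}\big).
\]

We bound the remaining average by taking absolute values inside. Put $D(\bn):=\prod_{i<j}(p_i(\bn)-p_j(\bn))$. The $\bn$ with $D(\bn)=0$ contribute $O((\log X)^\ell/N)$, which is acceptable. So is the contribution of the terms in which $\Lambda$ is evaluated at a higher prime power or at a prime below $X^{1/10}$.

Fix $\bn$ with $D(\bn)\ne0$. For each M\"obius factor, choose one of the two intervals of Theorem~\ref{T:Li} in which its argument has no prime factor; there are $2^k$ choices. Then $m$ avoids the class $-p_j(\bn)$ modulo each prime in that interval. For each von Mangoldt factor, it avoids this class modulo every prime below $X^{1/10}$. The classes are distinct modulo primes that do not divide $D(\bn)$. The upper bound sieve \cite[Theorem~2.2]{HR} and Mertens' theorem bound the average over $m$ by
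\[
\ll\Big(\frac{\log\log X}{\log H}+\frac1{(\log X)^{1/3-\varepsilon}}\Big)^k\prod_{p\mid D(\bn)}\Big(1+\frac{\ell+1}p\Big).
\]
The first factor has the required size, so it remains to see that the product has bounded mean in $\bn$. There are $O(\log N)$ primes dividing $D(\bn)$, so those above $\frac1{10}\log N$ contribute a bounded factor. The primes below this threshold have product at most $N^{1/2}$. For all but $O(1)$ of them, $D$ vanishes on a proportion $O(1/p)$ of $(\Z/p\Z)^r$. By the Chinese remainder theorem the mean is $\ll\prod_p(1+O(p^{-2}))\ll1$. \qed

\subsection{Proof of Corollary~\ref{C:signs}}
For all but $O(1)$ values of $m$, the indicator of the pattern is
\[
2^{-\ell-1}\prod_{j=0}^\ell\big(1+\epsilon_jf_j(m+p_j(\bn))\big).
\]
The constant term of this product is $2^{-\ell-1}$. Theorem~\ref{T:main} applies to each of the other terms. \qed

\end{document}
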